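\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{teoC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\pp}{\mathsf p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Lyapunov exponents of random volume-preserving maps]{Lyapunov exponents of random volume-preserving maps with center bundle of arbitrary dimension}
\author{Claude}
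\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random compositions of volume-preserving $C^1$ diffeomorphisms, seen as partially hyperbolic skew products over Bernoulli shifts. We prove that every accessible system is a continuity point for all center Lyapunov exponents in the $C^1$ topology. The dimension is arbitrary, and no irreducibility, bunching or mixing is assumed. In particular, non-uniform hyperbolicity persists near such systems. The same holds for linear cocycles over them. When the manifold is a point, this is the continuity theorem of Avila, Eskin and Viana.
\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponents of a smooth conservative system determine its entropy and, when none of them vanishes, open the way to Pesin theory. One would like to know whether this information survives a small perturbation. Are the exponents continuous? Is non-uniform hyperbolicity an open property?

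For a single map in the $C^1$ topology the answer is no. By the Ma\~n\'e--Bochi theorem \cite{Bo}, the positive exponent of a non-Anosov area-preserving map can be made arbitrarily small by a $C^1$-small perturbation; see \cite{BoV} for higher dimensions. Accessibility is expected to restore continuity. Liang, Marin and Yang \cite{LMY} studied accessible, pinched and bunched partially hyperbolic symplectic maps with 2-dimensional center. In the $C^r$ topology, $r\ge2$, they proved that non-uniform hyperbolicity is open and that the center exponents are continuous on an open and dense set. They also recorded Viana's conjecture that continuity holds at \emph{every} point. Their method needs the center to be 2-dimensional.

The passage from generic points to all points is also the hard part of the linear theory. For random matrix products, continuity at irreducible laws goes back to Furstenberg and Kifer \cite{FK} and Hennion \cite{H}. Reducible laws were treated in dimension two by Bocker and Viana \cite{BV}, with extensions in \cite{MV,BBB}, and in all dimensions by Avila, Eskin and Viana \cite{AEV}. For random diffeomorphisms, the closest results we know are those of Barrientos, Nisoli and Malicet \cite{BNM} and Barrientos \cite{Ba}. They give continuity, and H\"older continuity on an open and dense set, under quasi-irreducibility, which forbids invariant subbundles with a smaller top exponent. See also Cai, Duarte and Klein \cite{CDK} for cocycles over random translations.

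We remove the irreducibility hypothesis, in every dimension. Let $M$ be a closed connected manifold with normalized volume $\mu$. A \emph{law} is a compactly supported probability measure $\nu$ on $\Diff^1_\mu(M)$. It defines the skew product
$$((g_i)_{i\in\mathbb Z},x)\longmapsto((g_{i+1})_{i\in\mathbb Z},g_0x),$$
which preserves $\nu^{\mathbb Z}\times\mu$ and has center bundle $TM$. We call $\nu$ \emph{accessible} if the closed group generated by its support is transitive on $M$. As in \cite{AEV}, two laws are close if they are weak$^*$ close and their supports are Hausdorff close.

\begin{teoA} Every accessible law on $\Diff^1_\mu(M)$ is a continuity point for all the Lyapunov exponents.
\end{teoA}

\begin{teoB} If an accessible law is non-uniformly hyperbolic, then so is every law close to it.
\end{teoB}

The nearby laws may be finitely supported, and they need not be accessible or ergodic. We also prove these results for linear cocycles. That version contains the theorem of \cite{AEV}, which we do not use.

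Theorem A is the analogue of Viana's conjecture for skew products whose fiber map depends on one symbol, with no restriction on the center dimension. We do not prove the corresponding statement for smooth partially hyperbolic diffeomorphisms. Our argument uses that the past and the future of an orbit are independent given its position in the fiber, and this fails for them.

\section{Preliminaries and Statements}

From now on $M$ may be a point. Let $V\to M$ be a continuous real vector bundle with a continuous inner product. Let $\Aut(V)$ be the group of continuous automorphisms of $V$ that cover an element of $\Diff^1_\mu(M)$. Its topology is that of $C^1$ convergence on $M$ and uniform convergence on unit vectors. We use one letter for an automorphism and for its actions on $M$, on the exterior powers $\Lambda^rV$ and on the Grassmann bundles $\Gr_r(V)$, where $\Gr_0(V)=M$. The derivative identifies $\Diff^1_\mu(M)$ with a closed subgroup of $\Aut(TM)$.

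\begin{defn} A \emph{law} is a compactly supported probability measure $\nu$ on $\Aut(V)$. Let $G$ be the closed subgroup generated by $\supp\nu$. The law is \emph{accessible} if $G$ acts transitively on $M$.
\end{defn}

Here are some examples. If $M$ is a point, every law is accessible. On a torus, it is enough that $\supp\nu$ contain some $g$ and $\tau g$ with $\tau$ a minimal translation. On any $M$, it is enough that $\supp\nu$ contain arcs $s\mapsto\phi_i^sg$, where $\phi_i^s$ are volume-preserving flows whose generators satisfy H\"ormander's bracket condition. So accessible laws are dense among laws on $\Diff^1_\mu(M)$. They can be reducible: take a product of two such systems with different top exponents.

Write $g^{(n)}=g_n\cdots g_1$, with the $g_i$ independent of law $\nu$. For $\mu$-almost every $x$, the exponents $\lambda_1(\nu,x)\ge\lambda_2(\nu,x)\ge\cdots$ are defined by the almost sure limits
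$$\lambda_1+\dots+\lambda_r=\lim\frac1n\log\|g^{(n)}|\Lambda^rV_x\|.$$
The law is \emph{non-uniformly hyperbolic} if they are all non-zero at almost every $x$. If $\mu'$ is an ergodic probability invariant under all elements of $\supp\nu$, the same formula defines numbers $\lambda_i(\nu,\mu')$. For accessible $\nu$ the volume is ergodic (Lemma \ref{rigid}), and we write $\lambda_i(\nu)$. The precise form of Theorem A is the following.

\begin{teoA} Let $\nu$ be an accessible law on $\Diff^1_\mu(M)$ and $\eps>0$. Every law $\nu'$ in some neighborhood of $\nu$ satisfies $|\lambda_i(\nu',x)-\lambda_i(\nu)|<\eps$ for all $i$ and $\mu$-almost every $x$.
\end{teoA}

Accessibility cannot be dropped, as the Ma\~n\'e--Bochi theorem shows for Dirac laws. Neither can the convergence of supports, by an example of Kifer \cite{K1}.

\subsection{Linear cocycles} Theorems A and B follow from a statement that allows any invariant measure of the perturbation.

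\begin{teoC} Let $\nu$ be an accessible law on $\Aut(V)$ and let $\nu_k\to\nu$. Let $\mu_k$ be any ergodic probability invariant under all elements of $\supp\nu_k$. Then $\lambda_i(\nu_k,\mu_k)\to\lambda_i(\nu)$ for every $i$.
\end{teoC}

\subsection{Strategy of the proof}

In Kifer's example a rare step exchanges a fast direction with a slow one. When supports converge no single step can do this, but a long and improbable word might. For the effect to last a time $T$, the vector must land within $e^{-cT}$ of a subspace determined by the future. Independence then forces it into a subspace which is an approximate atom of its own conditional law, given the position.

The main point (Sections 3--5) is that an atom cannot travel from the fast region to the slow one. The squared masses of the atoms define a measure that is nearly invariant, with an error that stays bounded as time grows. A limit of such measures would have zero flux between different exponents. We show that an invariant measure always has positive flux towards the larger exponent.

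In Section 6 we use this to control growth on any time window that carries an atom, by induction on the dimension. A perturbed walk need not mix, so the relevant time scale depends on the position. Section 7 chooses this scale and completes the induction.

Several ingredients have a history. The study of heaviest atoms goes back to Furstenberg \cite{F}, and estimates on pairs of directions are central in \cite{BV,BBB}. Enlarging a span one vector at a time is an idea of \cite{AEV}. The use of density points to make invariant sections continuous follows Avila, Santamaria and Viana \cite{ASV}.

\section{Invariant subbundles}

Until the end of Section 7, $\nu$ is an accessible law. The laws it induces on exterior powers, invariant subbundles and quotients are accessible too.

\begin{lemma}\label{rigid}
\begin{enumerate}[label=\emph{(\alph*)}]
\item Let $\Theta$ be a $G$-invariant Radon measure on an invariant open subset of $\Gr_r(V)$. Its restriction to any compact set projects to an absolutely continuous measure on $M$.
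\item A measurable section of $\Gr_r(V)$, or a bounded measurable function on $M$, which is almost everywhere invariant under $\nu$-almost every $g$, agrees almost everywhere with a continuous $G$-invariant one.
\end{enumerate}
In particular, $\mu$ is ergodic and is the only $G$-invariant probability on $M$.
\end{lemma}
\begin{proof}
(a) Exhaust the open set by compact sets $Q_i$. Choose $x_0$ at which the projections of all the measures $\Theta|Q_i$ have finite upper density. Any $x$ is sent to $x_0$ by some $g\in G$, which is Lipschitz on $M$ and maps each $Q_i$ into some $Q_{i'}$. So the upper densities are finite at every point, and this implies absolute continuity.

(b) The automorphisms that preserve the section almost everywhere form a closed subgroup, which therefore contains $G$. The section has an approximate limit at almost every point, and $C^1$ diffeomorphisms preserve approximate limits. So the approximate limit exists everywhere and is $G$-invariant. It is a pointwise limit of averages over balls, hence of Baire class one, and so it has a point of continuity. By transitivity it is continuous.
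\end{proof}

We use Kifer's non-random filtration \cite[Chapter III, Theorem 1.2]{K2}. It says that there are numbers $\beta_0>\dots>\beta_l$ and measurable invariant subbundles $V=L^0\supset\dots\supset L^{l+1}=0$ with the following property. For almost every $x$ and every $u\in L^i_x\setminus L^{i+1}_x$, almost surely $\frac1n\log|g^{(n)}u|\to\beta_i$.

By Lemma \ref{rigid} the $L^i$ are continuous and $G$-invariant. Put $\lambda^+(u)=\beta_i$ on $L^i\setminus L^{i+1}$, over every point of $M$. Let $V^{<\lambda}$ and $V^{\le\lambda}$ be the subbundles where $\lambda^+<\lambda$ and $\lambda^+\le\lambda$. The inverse law gives in the same way a $G$-invariant function $\lambda^-$. Over almost every point it is the almost sure limit of $-\frac1n\log|g_{-n}^{-1}\cdots g_{-1}^{-1}u|$.

\begin{lemma}\label{ose} Let $R=V^{<\lambda_*}$.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $\lambda^-\le\lambda^+$ everywhere.
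\item For almost every $x$ and every $u\in V_x\setminus R_x$, almost surely $\frac1n\log\dist(g^{(n)}u,R)\to\lambda^+(u)\ge\lambda_*$.
\item If $z$ is the Pl\"ucker vector of a subspace of $R_x$ and $u\in V_x\setminus R_x$, then $\lambda^+(z\wedge u)\ge\lambda^+(z)+\lambda_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
By transitivity we may work over a typical point. There $\lambda^+(u)$ and $\lambda^-(u)$ are the largest and the smallest exponent among the Oseledets components of $u$. This gives (a). The bundle $R$ lies in the sum of the Oseledets spaces with exponent less than $\lambda_*$, and the angles between Oseledets spaces decay subexponentially. This gives (b). Finally, $|g^{(n)}(z\wedge u)|\ge|g^{(n)}z|\dist(g^{(n)}u,R)$ gives (c).
\end{proof}

For $W\in\Gr_r(V)$ with Pl\"ucker vector $z$, put $\chi^\pm(W)=\lambda^\pm(z)$. We call $W$ \emph{pure} if $\chi^+(W)=\chi^-(W)$. The pure subspaces form finitely many disjoint compact invariant sets $\mathcal K_\chi=\{\chi^+\le\chi\le\chi^-\}$. Let $\Omega\subset\Gr_r(V)$ be the complement of their union.

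\begin{prop}\label{flux} There are a compact set $Q_0\subset\Omega$ and a Lipschitz function $\psi$ on $\Gr_r(V)$, constant near each $\mathcal K_\chi$, such that:
\begin{enumerate}[label=\emph{(\alph*)}]
\item every point of $\Omega$ is mapped into the interior of $Q_0$ by a product of elements of $\supp\nu$ and their inverses;
\item every non-zero $G$-invariant Radon measure $\Theta$ on $\Omega$ satisfies
$$\iint(\psi\circ g-\psi)\,d\nu(g)\,d\Theta>0.$$
\end{enumerate}
\end{prop}
\begin{proof}
The set $P_\chi=\{\lambda^+\le\chi\le\lambda^-\}\subset\Lambda^rV$ is an invariant subbundle, all of whose Lyapunov exponents equal $\chi$. Given $\eps$, choose $N$ such that the maximum of $|\frac1N\log|g^{(N)}z|-\chi|$ over unit vectors $z\in P_\chi$ has mean less than $\eps$. Unit vectors close enough to $P_\chi$ obey the same bound with $2\eps$. The ergodic theorem now gives a closed neighborhood $\mathcal U_\chi$ of $\mathcal K_\chi$ with this property:
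\begin{itemize}
\item[$(*)$] a trajectory over a typical base orbit that stays in $\mathcal U_\chi$ for all large positive (negative) times has $\chi^+=\chi$ (respectively $\chi^-=\chi$).
\end{itemize}
Here we used that $\chi^\pm$ take finitely many values. Shrink these neighborhoods so that they are disjoint and no element of $\supp\nu$, or inverse of one, connects two of them. Let $Q_0$ be the closure of the complement of their union, and let $\psi=\chi$ on $\mathcal U_\chi$.

If (a) fails for $W$, its whole $G$-orbit lies in one $\mathcal U_\chi$. Move $W$ over a typical point. Then $(*)$ shows that $W$ is pure, a contradiction.

For (b), consider the invertible skew product $F$ that preserves $\nu^{\mathbb Z}\times\Theta$. By Lemma \ref{rigid}(a), almost every base orbit is typical. We claim that $F$ is totally dissipative. Otherwise, induce on a set $E$ of finite positive measure in the conservative part. Take the logarithmic growth of the Pl\"ucker vector over $l$ returns, divided by the time elapsed. For the next $l$ returns this tends to $\chi^+$, and for the previous $l$ returns to $\chi^-$. The two quantities are bounded and have the same distribution. So $\int_E(\chi^+-\chi^-)=0$, which is impossible since $\chi^+>\chi^-$ on $\Omega$.

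Hence almost every trajectory visits $Q_0$ finitely often. By $(*)$, $\psi$ is eventually equal to $\chi^+$ in the future and to $\chi^-$ in the past. The function $\psi\circ F-\psi$ is integrable, because it is supported over a compact subset of $\Omega$. Summing along trajectories, its integral equals the integral of $\chi^+-\chi^-$ over a fundamental domain, which is positive.
\end{proof}

\section{Approximating systems}

The induction leads outside the class of laws on $\Aut(V)$, so we enlarge it. Embed $V$ isometrically in $M\times\mathbb R^D$. Identify subspaces with their orthogonal projections, and measure the distance between two of them by the sup norm on $\mathbb R^{D^2}$. For a subbundle $R$, let $d(W,R)$ be the largest distance from a unit vector of $W$ to $R$.

\begin{defn} A \emph{system} of length $n$ consists of:
\begin{itemize}
\item a probability space $(\mathcal A,\pp)$ of \emph{symbols} and a map $a\mapsto g_a\in\supp\nu$;
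\item finite measure spaces $(Y_j,m_j)$ of \emph{states}, $0\le j\le n$, with maps $\pi\colon Y_j\to M$;
\item for each $a$ and $j<n$, a measure-preserving bijection $y\mapsto ay$ from a subset of $Y_j$ onto a subset of $Y_{j+1}$;
\item linear isomorphisms $B_{a,y}\colon V_{\pi(y)}\to V_{\pi(ay)}$.
\end{itemize}
Its \emph{defect} is at most $\eta$ if each $B_{a,y}$ is $\eta$-close to $g_a$ on unit vectors, and the distribution of $g_a$ is $\eta$-close to $\nu$ in a fixed metric for the weak$^*$ topology. A sequence of systems is \emph{approximating} if the lengths tend to infinity and the defects tend to zero.
\end{defn}

All spaces are standard, and all maps and selections are measurable. A \emph{path} is a point $(y_0,a_0,\dots,a_{n-1})$ of the measure space $\PP=m_0\times\pp^n$. It is \emph{alive} at time $j$ if the states $y_{i+1}=a_iy_i$ are defined up to $y_j$. We write $B^{[i,j]}$ for the product of the linear maps between times $i$ and $j$. The steps are injective and preserve measure. So a path alive at time $j$ can be described by $y_j$ and its word, and $\PP$ is then a restriction of $m_j\times\pp^n$. We obtain new systems by restricting to a time interval or to subsets of states, or by multiplying all the $m_j$ by one constant.

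We allow independent auxiliary random variables at each time. A \emph{process} of dimension $r$ is given by a stopping time $\sigma\in\{0,\dots,n,\infty\}$ and a subspace $W_\sigma\subset V_{\pi(y_\sigma)}$ determined by the history up to $\sigma$. We put $W_j=B^{[\sigma,j]}W_\sigma$ while the path is alive. Its \emph{mass} is $\PP(\sigma\le n)$. The distribution of $(y_j,W_j)$ has the form $\int\theta_{j,y}\,dm_j(y)$, where each $\theta_{j,y}$ has total mass at most $1$. Restricted to a time interval that begins after $\sigma$, a process is again a process, with the same measures $\theta_{j,y}$.

\subsection*{Conventions} We work with an approximating sequence, omit its index, and pass to subsequences freely. Constants do not depend on the index. We fix $C_0\ge2$, depending only on $(V,\nu)$, such that $e^{C_0}$ bounds the norms of the steps and their inverses, and their Lipschitz constants on the Grassmannians. All processes have bounded mass.

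An event is \emph{definite} if its measure is bounded below. A random subspace is \emph{far} from $R$ on an event if $d(\cdot,R)$ is bounded below there, and \emph{near} $R$ if $d(\cdot,R)\to0$ uniformly there. We often use the following \emph{dichotomy}: a definite event contains a definite event on which a given non-negative random variable is bounded below or tends to zero uniformly.

\begin{lemma}\label{reverse} Let $\cE_j$ be an increasing family of events, made of paths alive at time $n$. Let $h_j$ be the conditional measure of $\cE_j$ given $(y_j,a_j,\dots,a_{n-1})$. Then
$$\PP(\text{for some $j$, $\cE_j$ holds and $h_j\le\eps$})\le\eps\,m_n(Y_n).$$
\end{lemma}
\begin{proof}
Let $J$ be the largest $j$ with $h_j\le\eps$. The set $\{J=j\}$ depends only on $(y_j,a_j,\dots,a_{n-1})$, and these sets are disjoint in $Y_n\times\mathcal A^n$. The event is the union of the sets $\{J=j\}\cap\cE_j$. Each has at most $\eps$ times the measure of $\{J=j\}$.
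\end{proof}

\subsection{The collision measure} Let $W$ be a process and $t\ge cn$ for some constant $c>0$. Choose $s$ uniformly in $[t/4,t/2]$, and a grid of cubes of side $e^{-s}$ in $\mathbb R^{D^2}$ with uniformly distributed origin. Let $k(W,W')$ be the probability that $W$ and $W'$ lie in the same cube. Up to $O(1/n)$, this is the proportion of $s$ with $e^{-s}>\dist(W,W')$. Hence
\begin{equation}\label{kernel}
\begin{gathered}
k=0\ \text{ if }\dist\ge e^{-t/4},\qquad k\ge\tfrac12\ \text{ if }\dist\le e^{-t},\\
|k(B_{a,y}W,B_{a,y}W')-k(W,W')|\le C/n.
\end{gathered}
\end{equation}
The \emph{collision measure} at precision $t$ is the measure on $\Gr_r(V)$ given by
$$\Theta(\varphi)=\sum_{j=0}^n\iiint\varphi(W)\,k(W,W')\,d\theta_{j,y}(W)\,d\theta_{j,y}(W')\,dm_j(y).$$
Define $\Theta^a(\varphi)$ by replacing $\varphi(W)$ with $\varphi(B_{a,y}W)$, or with $\varphi(g_aW)$ where the step is undefined. The mass of $\Theta$ may be of order $n$, but the errors below are much smaller.

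\begin{lemma}\label{energy} If $0\le\varphi\le1$ has Lipschitz constant at most $e^{t/8}$, then
\begin{gather}
\int|\Theta^a(\varphi)-\Theta(\varphi)|\,d\pp(a)\le C+C\sqrt{\Theta(\varphi)},\label{inv}\\
\Big|\int\Theta^a(\varphi)\,d\pp(a)-\Theta(\varphi)\Big|\le C.\label{stat}
\end{gather}
\end{lemma}
\begin{proof}
Let $\|\theta_j\|^2$ be the mean over grids of $\int\sum_Q\theta_{j,y}(Q)^2\,dm_j(y)$, where $Q$ runs over the cubes. This is a Hilbert seminorm. Let $\theta^a_{j+1}$ be the image of $\theta_j$ under the step $a$, and $\bar\theta_{j+1}$ its mean over $a$. Then $\theta_{j+1}=\bar\theta_{j+1}+\varsigma_{j+1}$, where $\varsigma_{j+1}$ comes from the event $\sigma=j+1$. The total masses satisfy $\sum_j|\varsigma_j|\le C$.

Let $L_j^a\ge0$ be the part of $\|\theta_j\|^2$ carried by states where $a$ is undefined. The steps preserve measure, so \eqref{kernel} gives
$$\|\theta^a_{j+1}\|^2=\|\theta_j\|^2-L^a_j+O(1/n).$$
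Since fiber masses are at most $1$, we also have
$$\|\theta_{j+1}\|^2\le\int\|\theta^a_{j+1}\|^2d\pp-\int\|\theta^a_{j+1}-\bar\theta_{j+1}\|^2d\pp+3|\varsigma_{j+1}|.$$
Summing over $j$,
\begin{equation}\label{var}
\sum_j\int\big(L^a_j+\|\theta^a_{j+1}-\theta_{j+1}\|^2\big)\,d\pp\le C.
\end{equation}

Replace $\varphi$ by a constant $\varphi_Q$ on each cube of each fiber. The total error is $O(ne^{-t/8})$. Put $\Delta=\theta^a_{j+1,y}(Q)-\theta_{j+1,y}(Q)$. Up to an error with bounded $\pp$-mean, $\Theta^a(\varphi)-\Theta(\varphi)$ is obtained by summing
$$\varphi_Q\,\big(2\,\theta_{j+1,y}(Q)\,\Delta+\Delta^2\big)$$
over $j$ and $Q$, integrating over $y$ and averaging over grids. Cauchy--Schwarz and \eqref{var} give \eqref{inv}. The mean of $\Delta$ over $a$ is $-\varsigma_{j+1,y}(Q)$, which gives \eqref{stat}.
\end{proof}

\begin{lemma}\label{lln} Suppose that $m_0(Y_0)$ and $m_n(Y_n)$ are bounded, and consider only paths alive at time $n$. Let $R=V^{<\lambda_*}$.
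\begin{enumerate}[label=\emph{(\alph*)}]
\item Let $\lambda$ exceed all values of $\lambda^+$ on $R$, and let $I$ be a time interval of length at least $cn$. There is no definite event on which some line stays near $R$ during $I$ and is expanded by $e^{\lambda|I|}$ over $I$.
\item Let $u_j(y)$ be unit vector fields far from $R$, and let $\lambda<\lambda_*$. Then
$$\lim_{N\to\infty}\limsup\frac1n\sum_j\PP\big(|B^{[j,j+N]}u_j(y_j)|\le e^{\lambda N}\big)=0.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho_j(y)$ be the density of the distribution of $y_j$ with respect to $m_j$. By Lemma \ref{reverse}, $\rho_j(y_j)\ge\eps$ for all $j$ outside a set of measure $C\eps$. Apply \eqref{inv} to the process of dimension zero. Every limit of $\frac1n\sum_j\pi_*(\rho_j^2m_j)$ is $G$-invariant, hence a multiple of $\mu$. So, at a uniformly chosen time and on the event $\rho_j\ge\eps$, the distribution of $\pi(y_j)$ and the next $N$ maps $g_a$ has limits bounded by $(C/\eps)\,\mu\times\nu^N$.

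For (a), fix $\lambda'<\lambda$ above the values of $\lambda^+$ on $R$. On the event in question, the average over $I$ of $(\frac1N\log\|g^{(N)}|R\|-\lambda')_+$ is at least $\lambda-\lambda'-o(1)$. But the integral of this function with respect to $\mu\times\nu^N$ tends to zero as $N\to\infty$.

For (b), the distribution of $u_j(y_j)$ on the event $\rho_j\ge\eps$ converges to a measure on $V\setminus R$ with absolutely continuous projection. The next $N$ symbols are independent of it. Apply Kifer's theorem and let $\eps\to0$.
\end{proof}

\section{Atoms}

For a process $W$, put
$$\alpha_j=\theta_{j,y_j}\{W':\dist(W',W_j)\le e^{-t}\}.$$
We say that $W$ is \emph{atomic at precision $t$}, on an event and at given times, if $\alpha_j$ is bounded below there. By \eqref{kernel}, the expected number of times at which $\alpha_j\ge\eps$ and $W_j\in Q$ is at most $2\Theta(Q)/\eps$.

\begin{prop}\label{bounded} If $t\ge cn$, then $\Theta(Q)$ is bounded for every compact set $Q\subset\Omega$.
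\end{prop}
\begin{proof}
We may assume that $Q\supset Q_0$. Suppose that $A=\Theta(Q)\to\infty$. Let $O$ be the set of points that have a neighborhood of mass $O(A)$. It contains the interior of $Q_0$.

Let $g\in\supp\nu$, and let $\varphi$ be a bump function around $gW$. The symbols with $g_a$ close to $g$ have probability bounded below. By \eqref{inv}, one of them satisfies $|\Theta^a(\varphi)-\Theta(\varphi)|\le C+C\sqrt{\Theta(\varphi)}$. For such a symbol, $\Theta^a(\varphi)$ lies between the masses of two neighborhoods of $W$, which shrink with the support of $\varphi$. Hence $W\in O$ if and only if $gW\in O$. By Proposition \ref{flux}(a), $O\supset\Omega$.

So $\Theta/A$ converges on $\Omega$ to a non-zero Radon measure $\Theta_\infty$, which is $G$-invariant by \eqref{inv}. The increments of $\psi$ under the steps are supported in a fixed compact subset of $\Omega$. Therefore \eqref{stat} gives $\iint(\psi\circ g-\psi)\,d\nu\,d\Theta_\infty=0$. This contradicts Proposition \ref{flux}(b).
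\end{proof}

\begin{prop}\label{uphill} Let $R=V^{<\lambda_*}$, $t\ge cn$, $\eps>0$ and $\eta'\to0$. There is no definite event on which, for some random times $j_1<j_2$,
\begin{itemize}
\item $W_{j_1}$ is far from $R$ and $W_{j_2}$ is near $R$;
\item $\alpha_j\ge\eps$ whenever $j_1\le j\le j_2$ and $d(W_j,R)\ge\eta'$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\cE$ be such an event. Identify $V/R$ with $R^\perp$. A subspace $W$ close to $R$ is the graph of a linear map $\gamma\colon W_R\to V/R$, with $W_R\in\Gr_r(R)$. Put $\phi(W)=\log\|\gamma\|$, and $\phi=0$ where this is positive or undefined. Let $L\to\infty$ so slowly that $L=o(\log n)$, and that the following quantities are $o(e^{-3L})$: $\eta'$, $d(W_{j_2},R)$, the defect, and the components $R\to V/R$ of the steps. We study the zone $Z=\{-2L\le\phi\le-L\}$. Near $Z$, one step changes $\phi$ by a bounded amount.

\emph{Each layer has bounded mass.} Let $\nu^0$ be the law induced on $R\oplus V/R$. The compact set $Q$ of graphs with $|\log\|\gamma\||\le1$ contains no pure subspace for $\nu^0$. To see this, let $z_0$ and $z_1$ be the components of a pure Pl\"ucker vector in $\Lambda^rR$ and $\Lambda^{r-1}R\otimes V/R$. If both are non-zero, then Lemma \ref{ose}(a) gives $\lambda^+(z_0)=\lambda^+(z_1)$. But $|z_1|/|z_0|$ is comparable to $\|\gamma\|$, which grows exponentially over a typical point by Lemma \ref{ose}(b).

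Let $H_s$ be the identity on $R$ and multiplication by $e^s$ on $R^\perp$. For any choice of $s\in[L/2,3L]$, conjugation by $H_s$ turns our sequence into an approximating sequence for $\nu^0$. It maps the layer $\{|\phi+s|\le1\}$ onto $Q$, and it changes distances by at most $e^{CL}$. By \eqref{kernel}, our kernel $k$ is at most twice the kernel of precision $t/5$ in the conjugated system. Apply Proposition \ref{bounded}, choosing the worst $s$ for each index. We get
\begin{equation}\label{layer}
\Theta\{|\phi+s|\le1\}\le C\qquad\text{for all }s\in[L/2,3L].
\end{equation}

\emph{The base is equidistributed.} Let $\zeta$ be a cutoff in $\phi$ which equals $1$ on $Z$ and vanishes outside the two adjacent layers. Apply \eqref{inv} to $\zeta$ times a Lipschitz function on $M$. By \eqref{layer}, the right side is $O(\sqrt L)$ and the variation of $\zeta$ contributes $O(1)$. So the projection of $\zeta\Theta/L$ to $M$ converges to an invariant measure, that is, to a multiple of $\mu$.

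\emph{The drift points outwards.} Call a time $j$ \emph{active} if $W_j\in Z$, $\alpha_j\ge\eps$, and either $\phi(W_{j-1})>-L$ or $j-1$ is active. This depends only on the history up to $j$. By \eqref{layer}, the expected number of maximal runs of active times is bounded, and the expected number of active times is $O(L)$. The increments $\phi(W_{j+1})-\phi(W_j)$ add up to at most $C$ over any run. (If the path dies, use $g_{a_j}$ for its last step.) On $\cE$, some run crosses $Z$ and contributes at most $C-L$.

Record at each active time the pair $(W_R,\gamma/\|\gamma\|)$, and divide the expected occupation measure by $L$. It converges to a finite measure $\Lambda$ on a compact bundle over $M$, on which $G$ acts. The measure $\Lambda$ is $\nu$-stationary, because the expected number of runs is bounded. Its projection to $M$ is absolutely continuous, by the previous paragraph. Moreover,
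$$\iint\log\|g\gamma g^{-1}\|\,d\nu\,d\Lambda\le-\liminf\PP(\cE)<0.$$
By stationarity, the left side is also the mean of $\frac1N\log\|g^{(N)}\gamma(g^{(N)})^{-1}\|$ for every $N$. By Lemma \ref{ose}(b), the lower limit of this quantity is almost surely positive. This is a contradiction.
\end{proof}

An \emph{invariant subbundle} of a system is a family of subspaces $U(y)\subset V_{\pi(y)}$ with $B_{a,y}U(y)=U(ay)$. The next lemma turns an atomic process into one. It is the reason for allowing abstract states.

\begin{lemma}\label{labels} Put $K_0=20C_0$. Let $U$ be a process started at time $0$. Suppose that, on a definite event, $U$ is far from $R$ and atomic at precision $K_0n$ at all times, and $\|B^{[0,n]}|U_0\|\le e^{\lambda n}$. Then there is an approximating sequence with all $m_j(Y_j)\le1$, carrying an invariant subbundle $U$ of the same dimension which is far from $R$, such that $\|B^{[0,n]}|U\|\le2e^{\lambda n}$ on a definite set of paths.
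\end{lemma}
\begin{proof}
Let $t=K_0n$, and let $\alpha_j\ge\eps$ on the event. At each $(j,y)$, consider the subspaces whose $e^{-t}$-ball has $\theta_{j,y}$-measure at least $\eps$. Choose among them a maximal list with mutual distances greater than $2e^{-t}$. It has at most $1/\eps$ members, and its cardinality has $m_j$-integral at most $C/\eps$.

For $s\in[t/4,t/2]$, call $(j,y)$ \emph{clean} if no two members have distance in $[e^{-s-3C_0},e^{-s+3C_0}]$. Each state is unclean for a set of $s$ of length at most $6C_0/\eps^2$. So, for some $s$, a definite part of the event meets only boundedly many unclean states.

At a clean state, being at distance less than $e^{-s-3C_0}$ is an equivalence relation on the list. Keep one member of each class as a \emph{label}. At an unclean state, keep all members. Number the labels at each state. On the event, $U_j$ is within $e^{-s-2C_0}$ of a label $\widehat U_j$.

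Call labels $\widehat U$ at $y$ and $\widehat U'$ at $ay$ \emph{compatible} if $\dist(B_{a,y}\widehat U,\widehat U')\le e^{-s}$. Then $\widehat U_j$ and $\widehat U_{j+1}$ are compatible. Between two clean states, compatibility is a partial bijection. For the other steps, choose independently for each time $j$ a random pair of numbers in $\{1,\dots,\lceil1/\eps\rceil\}$. Retain only the pair of labels with these numbers, if it is compatible. A path with boundedly many unclean states keeps all its transitions with probability bounded below. Fix a choice for which a definite set of paths does so.

The new states are the pairs (state, label) with the label far from $R$, and the measure is $m_j$ times counting measure. The new steps are the retained ones. Compose each $B_{a,y}$ with an isometry, within $O(e^{-s})$ of the identity, so that it maps label to label. The norm of a product over $[0,n]$, restricted to the subspace, changes by $O(ne^{C_0n-s})=o(e^{-C_0n})$. Finally, rescale the measures.
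\end{proof}

The last lemma of this section produces atoms. For a seminorm $\cN$, write $\cN(W)$ for its maximum over the unit vectors of $W$.

\begin{lemma}\label{extend} Suppose that $m_n(Y_n)$ is bounded, and let $\ell\le n$ and $t\ge cn$. Let $W$ be a process of dimension $r$ inside an invariant subbundle $U$. Let $\cN$ be a seminorm on $U(y_\ell)$ determined by $(y_\ell,a_\ell,\dots,a_{n-1})$. Suppose that, on a definite event of paths alive at time $n$, we have $\sigma\le\ell$, $W_\sigma$ is far from $R=V^{<\lambda_*}$, and $\cN(W_\ell)\le1$. Then one of the following holds on a definite subevent.
\begin{enumerate}[label=\emph{(\alph*)}]
\item $W$ is far from $R$ and atomic at precision $t$ throughout $[\sigma,\ell]$.
\item Some process $W^+$ of dimension $r+1$ inside $U$ starts by time $\ell$, is far from $R$ at its start, and satisfies $\cN(W^+_\ell)\le Ce^{t+2C_0(\ell-\sigma)}$.
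\end{enumerate}
\end{lemma}
\begin{proof}
Call a subspace $W'$ at time $j\le\ell$ \emph{admissible} if $\cN(B^{[j,\ell]}W')\le1$. This depends on the future of the path. Apply Lemma \ref{reverse} to the events $\{\sigma\le j,\ \cN(W_\ell)\le1\}$. For small $\eps$, after shrinking our event, the admissible subspaces have $\theta_{j,y_j}$-measure at least $2\eps$ for every $j\in[\sigma,\ell]$.

For $\eta>0$, let $\sigma_\eta$ be the first $j\in[\sigma,\ell]$ with $d(W_j,R)\ge\eta$ and $\alpha_j<\eps$. This is a stopping time. Suppose first that, for some $\eta$, it is finite on a definite subevent. At time $j=\sigma_\eta$, draw $W'$ from $\theta_{j,y_j}$, using a new auxiliary variable. On that subevent, with probability at least $\eps$, the subspace $W'$ is admissible and at distance more than $e^{-t}$ from $W_j$. Add to $W_j$ a unit vector of $W'$ at maximal distance from it. The resulting process satisfies (b).

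Otherwise, let $\eta'\to0$ slowly. On a definite subevent, $\alpha_j\ge\eps$ whenever $d(W_j,R)\ge\eta'$. The dichotomy and Proposition \ref{uphill} show that $W$ stays far from $R$ on a definite subevent. This gives (a).
\end{proof}

\section{Growth along covered paths}

The following is the main technical result. We prove it by induction on $q$, for all bundles and accessible laws at once.

\begin{teo}\label{main} Let $\lambda<\lambda_*$, and let $U$ be a process of dimension $q$ started at time $0$ in an approximating sequence. There is no definite event on which $U_0$ is far from $V^{<\lambda_*}$, $U$ is atomic at precision $K_0n$ throughout $[0,n]$, and $\|B^{[0,n]}|U_0\|\le e^{\lambda n}$.
\end{teo}

In this section and the next, we assume the theorem in dimensions less than $q$. We fix $\lambda_*$ and put $R=V^{<\lambda_*}$.

Consider a system with an invariant subbundle $U$ of dimension $q$. Suppose we are given $q+1$ fields of non-zero covectors $\xi$ on $U$ over $Y_n$, and measures $\vartheta_{i,y}$ of mass at most $1$ on the unit sphere of $U(y)$. A path alive at time $n$ is \emph{$(c,\eps_1)$-covered} if, for every $i\le n$, one of the fields $\xi$ satisfies
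\begin{equation}\label{covered}
\vartheta_{i,y_i}\big\{v:\ |\xi B^{[i,n]}v|\le e^{-cn}\,\|\xi B^{[i,n]}|U\|\big\}\ge\eps_1.
\end{equation}

\begin{prop}\label{growth} Fix $c,\eps_1,\eta_0,\eps_2>0$ and $\lambda_2<\lambda_*$. The following holds for every such system with small enough defect and large enough length. Suppose that $d(U(y),R)\ge\eta_0$ at all states, and let $v_0$ be a unit vector field in $U$ over $Y_0$ with $\dist(v_0,R)\ge\eta_0$. Then the $(c,\eps_1)$-covered paths with $|B^{[0,n]}v_0|\le e^{\lambda_2n}$ have measure at most $\eps_2\,(m_0(Y_0)+m_n(Y_n))$.
\end{prop}
\begin{proof}
Otherwise, after rescaling the measures, there is an approximating sequence with bounded masses at both ends in which these paths form a definite event. Fix $\lambda_2<\lambda_3<\lambda_4<\lambda_*$, with $\lambda_3$ above all values of $\lambda^+$ on $R$. Let $\ell=\lfloor\gamma n\rfloor$, where the small constant $\gamma$ is chosen last. In this proof, constants named $K$, or appearing in exponents, depend only on $V$, $\nu$ and the $\lambda_i$.

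\emph{Step 1: a far vector that becomes slow.} Put $v_j=B^{[0,j]}v_0$. Let $h$ be a multiple of $\ell$ in $[0,n]$ that maximizes $\log|v_h|-\lambda_3h$ among such multiples. We may assume that $h/\ell$ is constant on the event. This function vanishes at $0$ and is at most $(\lambda_2-\lambda_3)n$ at $n$. So $n-h\ge c_1n$, with $c_1>0$ independent of small $\gamma$.

If $h>0$, then $v$ grows by at least $e^{\lambda_3\ell}$ over $[h-\ell,h]$. By Lemma \ref{lln}(a) and the dichotomy, on a definite subevent $v$ is far from $R$ at some time of this interval. If $h=0$, it is far at time $0$. From now on we count time from $\max(0,h-\ell)$, and still call the final time $n$. Define
$$\cN_i(u)=\max_{i\le j\le n}e^{-\lambda_3(j-i)}|B^{[i,j]}u|.$$
Start the line of $v$ at the first time it is at a fixed distance from $R$. On a definite event, this process starts by time $\ell$, is far at its start, and satisfies $\cN_\ell\le e^{C\ell}$.

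\emph{Step 2: iterating Lemma \ref{extend}.} The seminorm $\cN_i$ depends only on the future from time $i$, and
\begin{equation}\label{semi}
\cN_{i'}(B^{[i,i']}W)\le e^{C(i'-i)}\cN_i(W)\qquad\text{for }i\le i'.
\end{equation}
Let $K_1$ be at least twice the constants $K_0$ of all the exterior powers of $V$. Let $K'$ be large in terms of $K_1$ and $C$, let $K\ge K'$, and put $\ell_r=K^{r-1}\ell$.

Say that \emph{stage $r$ is reached} if, on a definite subevent, some process of dimension $r$ in $U$ starts by time $\ell_r$, is far at its start, and satisfies $\cN_{\ell_r}\le e^{K'\ell_r}$. Stage $1$ is reached. At stage $r<q$, \eqref{semi} gives $\cN_{\ell_{r+1}}\le e^{(C+1)\ell_{r+1}}$ on the process. Apply Lemma \ref{extend} to the normalized seminorm, with $t=K_1\ell_{r+1}$. Either stage $r+1$ is reached, or the process is far and atomic at precision $K_1\ell_{r+1}$ on $[\ell_r,\ell_{r+1}]$. This alternative uses only \eqref{semi} and the dependence on the future.

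Choose $K$ with $(\lambda_4-\lambda_3)(K-1)>K'+C$. In the second case, the norm on the process over $[\ell_r,\ell_{r+1}]$ is at most
$$e^{\lambda_3(\ell_{r+1}-\ell_r)+K'\ell_r}\le e^{\lambda_4(\ell_{r+1}-\ell_r)}.$$
This contradicts Theorem \ref{main} in dimension $r$. So stage $q$ is reached, and on a definite event
\begin{equation}\label{slowU}
\cN_{\ell_q}(U)\le e^{K'\ell_q}.
\end{equation}

\emph{Step 3: a proper atom.} At time $\ell_q$, draw a vector from $\vartheta$. The paths are covered. So, on a definite subevent and for one fixed field $\xi$, this vector satisfies the inequality in \eqref{covered}. Let $n_0$ be the original length, and put
$$\cN'_i(u)=e^{cn_0}\,|\xi B^{[i,n]}u|\big/\|\xi B^{[i,n]}|U\|.$$
These seminorms depend only on the future and satisfy \eqref{semi}. Let $b$ bound the number of values of $\lambda^+$ on each exterior power. Run the alternative of Step 2 with $\cN'$, with the times $\ell'_r=K^{b(r-1)}\ell_q$, and with the zero bundle in place of $R$.

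Take $\gamma$ so small that all these times are available and $K'\ell'_q<cn_0$. Since $\cN'(U)=e^{cn_0}$, stage $q$ cannot be reached. Hence, on a definite subevent of \eqref{slowU}, some process $W\subset U$ of dimension $r<q$ is atomic at precision $K_1\ell'_{r+1}$ on $[\ell'_r,\ell'_{r+1}]$.

\emph{Step 4: the subspace or the quotient grows.} Put $u_i=K^i\ell'_r$ for $0\le i\le b$. Let $z_j$ be the Pl\"ucker line of $W_j$, which is an atomic process in $\Lambda^rV$. By the dichotomy we may assume that there are values $\chi_0\le\dots\le\chi_b$ of $\lambda^+$ with this property: $z_j$ is near $(\Lambda^rV)^{\le\chi_i}$ for all $j\in[u_0,u_i]$, and far from $(\Lambda^rV)^{<\chi_i}$ for some such $j$.

Choose $i$ with $\chi_i=\chi_{i+1}=\chi$, and let $I=[u_i,u_{i+1}]$. By Proposition \ref{uphill}, we may assume that $z_{u_i}$ is far from $(\Lambda^rV)^{<\chi}$. Fix $\eps>0$ with $\lambda_4+2\eps<\lambda_*$. By Lemma \ref{lln}(a), we may also assume that the Jacobian on $W$ over $I$ is at most $e^{(\chi+\eps)|I|}$. We claim that, on a definite subevent,
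\begin{equation}\label{fastU}
\|B^I|U\|\ge e^{\lambda_4|I|}.
\end{equation}

If $W_{u_i}$ is far from $R$, this is Theorem \ref{main} for $W$. Otherwise we may assume that it is near $R$. Consider the process $z_j\wedge U(y_j)\subset\Lambda^{r+1}V$. It has dimension $q-r<q$. It is a Lipschitz function of $W_j$, so it is atomic at the required precision. Since $U$ is far from $R$, Lemma \ref{ose}(c) and compactness show that at time $u_i$ it is far from $(\Lambda^{r+1}V)^{<\chi+\lambda_*}$. By Theorem \ref{main}, the norm on it over $I$ is at least $e^{(\chi+\lambda_*-\eps)|I|}$ on a definite subevent. That norm is the Jacobian on $W$ times the norm on $U/W$. This proves \eqref{fastU}.

On the other hand, \eqref{slowU} and \eqref{semi} give $\log\|B^I|U\|\le\lambda_3|I|+(K'+C)u_i$. Since $|I|=(K-1)u_i$, this contradicts \eqref{fastU} and the choice of $K$.
\end{proof}

\section{Choice of the time scale}

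We now prove Theorem \ref{main} in dimension $q$. Suppose it fails. By Proposition \ref{uphill} and the dichotomy, we may assume that $U$ stays far from $R$ on the event. By Lemma \ref{labels}, we may then assume that $U$ is an invariant subbundle far from $R$, that all $m_j(Y_j)\le1$, and that $\|B^{[0,n]}|U\|\le2e^{\lambda n}$ on a definite set of paths.

Choose a unit vector field $v_0$ in $U$ that is far from $R$, and put $v_j=B^{[0,j]}v_0$. Let $\theta_{j,y}$ now be the conditional measures of $v_j/|v_j|$. Define
$$\cS_t(j,y)=\max_\xi\ \theta_{j,y}\{v:|\xi(v)|\le e^{-t}\},$$
where $\xi$ runs over the unit covectors on $U(y)$. This is non-increasing in $t$. Let $\QQ$ be the measure on pairs (time $j$, history alive up to $j$) obtained by averaging $\PP$ over $1\le j\le n$. Its mass is at most $1$. Fix $\lambda<\lambda_1<\lambda_2<\lambda_*$.

\subsection*{Step 1: slow times} Call $j$ \emph{slow} if $|v_j|\le e^{\lambda_1s}|v_{j-s}|$ for all $s\le j$. These are the record minima of $\log|v_j|-\lambda_1j$. So, as in Pliss's lemma, they have definite density on our definite set of paths.

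Let $N\to\infty$ slowly. Among sufficiently many translates of the set of slow times by multiples of $N$, two overlap in a definite set. So for some bounded multiple $N'$ of $N$, both $j$ and $j+N'$ are slow on a definite set of pairs (time, path). By Lemma \ref{lln}(b), we may assume that $\|B^{[j,j+N']}|U\|\ge e^{\lambda_2N'}$ on this set. The top singular covector $\xi$ of this map then satisfies $|\xi(v_j)|\le e^{-T_1}|v_j|$, where $T_1=(\lambda_2-\lambda_1)N'$. This covector depends only on the future. Hence the part of the set where $\cS_{T_1}(j,y_j)<2\eps_1$ has measure at most $2\eps_1$.

Apply also Lemma \ref{reverse}, on $[0,j]$, to the event that $j$ is slow. We obtain constants $\beta,\eps_1>0$ and a set $\mathcal G$ with $\QQ(\mathcal G)\ge\beta$, on which:
\begin{enumerate}[label=(G\arabic*)]
\item $j$ is slow and $j\ge\beta n$;
\item $\cS_{T_1}(j,y_j)\ge2\eps_1$;
\item $\theta_{j-s,y_{j-s}}\{v:|B^{[j-s,j]}v|\le e^{\lambda_1s}\}\ge2\eps_1$ for every $s\le j$.
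\end{enumerate}

\subsection*{Step 2: weights} We want the largest precision at which a state sees a heavy hyperplane. A sharp threshold would be unstable along paths, so we spread the choice over several scales. Define the following functions of $(j,y)$:
$$x_t=(\cS_t-\eps_1)_+,\qquad E_t=\int_t^nx_{t'}^2\,\frac{dt'}{t'},\qquad w_t=x_t^2\,\mathbf 1_{\{E_t\le1\}},$$
with $E_t=0$ for $t\ge n$. Let $T_0=\sqrt{T_1}$. By (G2), $E_{T_0}\ge1$ on $\mathcal G$, and so $\int_{T_0}^nw_t\,dt/t=1$ there. Let $\QQ'$ be the measure $w_t(j,y_j)\frac{dt}t\,d\QQ$ on $[T_0,n]\times\mathcal G$. Its mass is at least $\beta$. For $0<c'\le1\le K'$ we also have, at every state,
\begin{equation}\label{overlap}
\int_0^nx_{c't}^2\,\mathbf 1_{\{E_{K't}\le4\}}\,\frac{dt}t\le4+\log(K'/c').
\end{equation}
Indeed, if $t^*$ is the infimum of the $t$ with $E_{K't}\le4$, split the range of $c't$ at $K't^*$.

\subsection*{Step 3: stability of the weights} Let $\xi_t(j,y)$ realize the maximum in $\cS_t(j,y)$. Let $M_s$ be the conditional measure of the histories with $|\xi_t(v_j)|\le e^{-t}|v_j|$, given $y_j$ and the last $s$ symbols. This is a martingale on $Y_j\times\mathcal A^j$. It satisfies $M_0=\cS_t(j,y_j)$, and it vanishes when $y_{j-s}$ is undefined. Otherwise, for $s\le t/(4C_0)$,
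\begin{equation}\label{pull}
\begin{aligned}
M_s&\le\theta_{j-s,y_{j-s}}\big\{v:|\xi_tB^{[j-s,j]}v|\le e^{2C_0s-t}\,\|\xi_tB^{[j-s,j]}|U\|\big\}\\
&\le\cS_{t-2C_0s}(j-s,y_{j-s}).
\end{aligned}
\end{equation}
Write $\cS'$ for the last quantity, with $\cS'=0$ when $y_{j-s}$ is undefined. Put
$$I_t=\frac1n\sum_{j=0}^n\int\cS_t^2\,dm_j,\qquad\Delta(t,s)=I_{t-2C_0s}-I_t+\frac sn.$$
Martingale increments are orthogonal and the steps preserve measure. Therefore the integral of $(M_s-M_0)^2+(\cS'^2-M_s^2)$, averaged over $j\ge s$, is at most $\Delta(t,s)$. By Doob's inequality and $(\cS'-M_s)^2\le\cS'^2-M_s^2$,
\begin{gather}
\int_{j\ge s}\max_{s'\le s}(M_{s'}-M_0)^2\,d\QQ\le4\Delta(t,s),\label{doob}\\
\int_{j\ge s}\big(\cS_t(j-s,y_{j-s})-\cS_t(j,y_j)\big)_+^2\,d\QQ\le2\Delta(t,s).\label{upper}
\end{gather}
The function $I_t$ is non-increasing and bounded by $2$. Hence
\begin{equation}\label{tele}
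\int_0^n\Delta(t,\delta t)\,\frac{dt}t\le C\delta\qquad\text{for }\delta\le1/(4C_0).
\end{equation}

Let $J(s,T)$ be the set where $j\ge s$, $E_T(j,y_j)\le1$ and $E_T(j-s,y_{j-s})>4$. The triangle inequality in $L^2([T,n],dt/t)$ and \eqref{upper} give $\QQ(J(s,T))\le2\int_T^n\Delta(t,s)\,dt/t$. Changing the order of integration and using \eqref{tele},
\begin{equation}\label{jump}
\int_0^n\QQ\big(J(\lfloor\kappa t\rfloor,K't)\big)\,\frac{dt}t\le\frac{C\kappa}{K'}\qquad\text{whenever }K'\ge4C_0\kappa.
\end{equation}
The constants in \eqref{tele} and \eqref{jump} depend only on $C_0$.

\subsection*{Step 4: propagation to longer windows} Put $c=(\lambda_2-\lambda_1)/4$. Call a length $s\le j$ \emph{good} if $\|B^{[j-s,j]}|U\|\ge e^{\lambda_2s}$. Choose $\gamma\in(0,1)$ so small that, if $s'$ is good and $s'\le s\le(1+2\gamma)s'$, then $\|B^{[j-s,j]}|U\|\ge e^{(\lambda_1+2c)s}$. Fix an orthonormal basis of covectors on each $U(y)$. For such $s$, if it is large, (G3) shows that some basis covector $\xi$ satisfies
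\begin{equation}\label{heavy}
\theta_{j-s,y_{j-s}}\big\{v:|\xi B^{[j-s,j]}v|\le e^{-cs}\|\xi B^{[j-s,j]}|U\|\big\}\ge2\eps_1.
\end{equation}
In particular $x_{cs}(j-s,y_{j-s})\ge\eps_1$.

Let $K$ be a large constant, to be fixed in Step 5. Let $\delta<\beta$ be small. Put $s_i=\lfloor\delta t(1+\gamma)^i\rfloor$ for $0\le i\le i_*$, where $i_*$ is the first index with $\delta(1+\gamma)^{i_*}\ge2K$. By (G1), $s_0<j$.

\medskip
\noindent\emph{Claim.} On a set of $\QQ'$-measure at least $\beta/2$, we have $j>s_{i_*}$ and all the $s_i$ are good.
\medskip

First discard the set where $\max_{s\le s_0}|M_s-M_0|>x_t/2$. On it, $w_t$ is at most four times the square of this maximum. By \eqref{doob} and \eqref{tele}, its $\QQ'$-measure is at most $\beta/8$ if $\delta$ is small. Next, discard the sets $J(s_i,K't)$. By \eqref{jump}, they have total $\QQ'$-measure at most $\beta/8$ if $K'$ is large. Put
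$$c'=\min(1/2,c\delta/2),\qquad\bar w_t=x_{c't}^2\,\mathbf 1_{\{E_{K't}\le4\}}.$$

We argue by induction on $i$. Suppose that $s_0,\dots,s_{i-1}$ are good and that $s_i<j$. Then the path is covered on $[j-s_i,j]$, with $\vartheta=\theta$, with the covectors $\xi_t$ and the basis, and with constants $(c'/4K,\eps_1)$. For $s\le s_0$ this follows from \eqref{pull} and $M_s\ge\eps_1+x_t/2$. For $s_0<s\le s_i$ it follows from \eqref{heavy}. The same two facts, and the exclusion of $J(s_i,K't)$, give
$$\bar w_t(j-s_i,y_{j-s_i})\ge\tfrac14\eps_1^2\,w_t(j,y_j).$$

For each $u>0$, apply Proposition \ref{growth} on $[j-s_i,j]$, with initial states $\{\bar w_t>\eps_1^2u/4\}$ and final states $\{w_t>u\}$. This is allowed for any fixed $\eps_2$, because $s_i\ge\lfloor\delta T_0\rfloor\to\infty$. Integrate over $u$ and $t$, and average over $j$. The set where $s_i$ is not good has $\QQ'$-measure at most
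$$\frac{\eps_2}n\sum_{j=0}^n\iint\big(w_t+4\eps_1^{-2}\bar w_t\big)\,dm_j\,\frac{dt}t.$$
By \eqref{overlap}, this is at most $C\eps_2$.

If instead $s_{i-1}<j\le s_i$, the path is covered on all of $[0,j]$, for the same reasons. Proposition \ref{growth}, applied to the original field $v_0$, gives $|v_j|>e^{\lambda_2j}$ outside a set of measure $2\eps_2$. This is incompatible with $j$ being slow. For given $j$, the values of $t$ concerned have bounded $dt/t$-measure. So this case also has $\QQ'$-measure at most $C\eps_2$. There are boundedly many $i$ and $\eps_2$ is arbitrary, so the Claim follows.

\subsection*{Step 5: counting scales} By the Claim, there is a set of $\QQ$-measure at least $\beta/2$ on which the following holds for some $t$. For every real $s\in[t,Kt]$, we have $s<j$ and
$$E_s(j,y_j)\le1,\qquad x_{cs/2}(j-\lfloor s\rfloor,y_{j-\lfloor s\rfloor})\ge\eps_1.$$
The second inequality comes from \eqref{heavy}. For each such $s$, either the history lies in $J(\lfloor s\rfloor,4C_0s)$, or the state at time $j-\lfloor s\rfloor$ satisfies $x_{cs/2}\ge\eps_1$ and $E_{4C_0s}\le4$. Integrate with respect to $ds/s$ and $\QQ$. By \eqref{jump} and \eqref{overlap},
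$$\frac\beta2\log K\le C+\frac2{\eps_1^2}\Big(4+\log\frac{4C_0}{\min(1,c/2)}\Big).$$
The right side does not depend on $K$. Choosing $K$ large gives a contradiction, and Theorem \ref{main} is proved. \qed

\section{Proof of Theorems A, B and C}

\begin{proof}[Proof of Theorem C]
By passing to exterior powers, it is enough to treat the top exponent. Every limit of $\mu_k$ is $G$-invariant, so $\mu_k\to\mu$ by Lemma \ref{rigid}. For every $N$,
$$\lambda_1(\nu_k,\mu_k)\le\frac1N\iint\log\|g^{(N)}|V_x\|\,d\nu_k^N\,d\mu_k(x).$$
Hence $\limsup\lambda_1(\nu_k,\mu_k)\le\lambda_1(\nu)$.

Suppose that $\lambda_1(\nu_k,\mu_k)<\lambda<\lambda_1(\nu)$ along a subsequence. Choose $n_k\ge k$ such that $\|g^{(n_k)}|V_x\|\le e^{\lambda n_k}$ on a set of $\nu_k^{n_k}\times\mu_k$-measure at least $1/2$. Define a system of length $n_k$ as follows. The symbols are $(\supp\nu_k,\nu_k)$, and $g_a$ is a point of $\supp\nu$ nearest to $a$. The states are $(M,\mu_k)$ at all times, and each $a$ acts by itself.

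These systems form an approximating sequence. The process $U=V$ is atomic at every precision. It is far from $V^{<\lambda_1(\nu)}$, which is a proper subbundle. This contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
For any law $\nu'$, almost every ergodic component of $\mu$ is invariant under $\supp\nu'$. The exponents $\lambda_i(\nu',x)$ are those of the component of $x$. If Theorem A failed, we could choose $\nu_k\to\nu$ and components $\mu_k$ that contradict Theorem C for $V=TM$. Theorem B follows from Theorem A with $\eps=\min_i|\lambda_i(\nu)|$.
\end{proof}

\end{document}
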